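\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nCat}{n\mathbf{Cat}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\hE}{\widehat E}
\newcommand{\hP}{\widehat P}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\Gal}{\mathrm{Gal}(\overline{\Q}/\Q)}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
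\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Symmetries of the Periodic Table}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the self-equivalences of the totality of $k$-tuply monoidal $n$-categories, and of the totality of finite ones. They are exactly the automorphisms of the truncated little $k$-cubes operad and of its profinite completion, respectively. We deduce that the group of self-biequivalences of the 2-category of finite braided monoidal categories is the profinite Grothendieck--Teichm\"uller group, whereas without finiteness there are just two. We show that this group, and hence the absolute Galois group of $\Q$, acts faithfully on equivalence classes of objects, and that every open subgroup occurs as a stabiliser. In all the other rows of the Periodic Table we show that the symmetry group is solvable, and we compute it in a range.
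\end{abstract}

\section*{Introduction}

In this paper we prove a unicity theorem for the Periodic Table of $n$-categories. The entry in row $k$ and column $n$ of this table, which is due to Baez and Dolan \cite{bd}, consists of the $k$-tuply monoidal $n$-categories. These can be described as degenerate $(n+k)$-categories, as iterated monoids, or as $n$-categories with explicit structure such as a braiding.

Comparing these descriptions is delicate, because one must first find the right totality of each kind of structure \cite{cg2}. Cheng and Gurski \cite{cg} use iterated icons to build 2-categories of doubly and triply degenerate structures, and identify them with the 2-categories of 2-tuply and 3-tuply monoidal categories. The passage from there to braided and symmetric monoidal categories is due to Joyal and Street \cite{js}. For homotopical $n$-categories, Gepner and Haugseng \cite{gh} relate degenerate and monoidal structures in all dimensions.

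Once a comparison exists, we would like to know whether it is the only one. The equivalences between two models of an entry form a torsor for the group of self-equivalences of either, so the problem is to find this group. When there is no monoidal structure, the unicity theorems of To\"en \cite{toen} and of Barwick and Schommer-Pries \cite{bsp} say that the only symmetries of the homotopy theory of $(\infty,n)$-categories are the reversals of cells.

For the other rows, the answer changes drastically if we restrict to finite structures. Our main result for braided monoidal categories is the following (Theorems~\ref{rowtwo} and \ref{belyi}).

\medskip
\noindent\textbf{Theorem.} \emph{Consider the 2-category of finite braided monoidal categories, strong braided functors and monoidal transformations.
\begin{itemize}
\item Its group of self-biequivalences, up to equivalence, is the profinite Grothendieck--Teichm\"uller group $\GT$.
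\item This group acts faithfully on equivalence classes of objects, and the stabilisers are exactly its open subgroups.
\end{itemize}
By contrast, the 2-category of all braided monoidal categories has only the identity and the mirror symmetry.}
\medskip

Since $\GT$ contains $\Gal$, every finite braided monoidal category has a field of moduli, and we will see that every number field occurs.

This is a case of a result about the whole table (Theorem~\ref{unicity}). Write $\cM_{n,k}$ for the $(n+1)$-category of $k$-tuply monoidal $n$-categories, and $\cF_{n,k}$ for that of the finite ones. Let $E_k$ be the little $k$-cubes operad, and let $\hE_{n,k}$ be the profinite completion of its Postnikov truncation $\tau_{\le n}E_k$. For all $n\ge0$ and $k\ge1$ we prove that
\[
\Aut(\cM_{n,k})\simeq\Aut(\tau_{\le n}E_k),\qquad
\Aut(\cF_{n,k})\simeq\Aut(\hE_{n,k}).
\]
The groups $\Gamma_{n,k}=\pi_0\Aut(\cF_{n,k})$ then begin as follows.
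\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccc}
 & n=0&1&2&3&4&5&6\\ \hline
k=1&\Z/2&\Z/2&\Z/2&\Z/2&\Z/2&\Z/2&\Z/2\\
2&1&\GT&\GT&\GT&\GT&\GT&\GT\\
3&1&1&\hZ^\times&*&*&*&*\\
4&1&1&1&\hZ^\times&\hZ^\times&*&*\\
5&1&1&1&1&\hZ^\times&\hZ^\times&\hZ^\times\\
6&1&1&1&1&1&\hZ^\times&\hZ^\times
\end{array}
\]
We do not compute the starred groups, but we show that they are solvable and map onto $\hZ^\times$. Thus the braided row is the only one whose symmetry groups contain $\Gal$.

The action of $\GT$ on braided structures is Drinfeld's \cite{dr}. He considers ways of changing the associator and braiding by fixed formulae in braids, keeping the category and its tensor product. Horel \cite{horel} identifies $\GT$ with the homotopy automorphisms of the profinite little 2-cubes operad, and Fresse \cite{fresse} proves the rational analogue. We use Horel's theorem. What we add is that \emph{every} symmetry of the totality comes from the operad. We do not assume that a symmetry is given by formulae, or is continuous, or even preserves underlying categories.

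The idea is to recover first the forgetful functor, and then the operad from the natural operations on that functor. The second step follows Lawvere's duality of structure and semantics \cite{law}; see \cite{dhl} for strict operads, and \cite{rei} for operations on finite algebras. The difficulty is that the finite totality has no free objects, and in higher dimensions we cannot approximate them just by taking quotients. Instead we build finite approximations one monomial at a time.

The sections are arranged as follows. Section~\ref{totalities} defines the totalities, and Section~\ref{background} collects the results we need about operads and completions. In Section~\ref{operations} we compute the natural operations, and in Section~\ref{symmetries} we prove the unicity theorem. In Section~\ref{rows} we work out its consequences row by row, and in Section~\ref{galois} we study the action on objects.

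\section{Totalities}\label{totalities}

In this section we fix our framework. An $n$-category is a weak $(n,n)$-category in the homotopical sense \cite{gh}, and $\nCat$ is the $(n+1)$-category of small ones. Limits, colimits and mapping spaces are meant $\infty$-categorically. We identify $n$-groupoids with $n$-types, and we use the following standard facts \cite{gh,hinich,lou}.
\begin{itemize}
\item For $0\le j\le n$, the space $C_j$ of $j$-cells of an $n$-category $C$ is an $n$-type. The functors $C\mapsto C_j$ preserve products and filtered colimits, and jointly detect equivalences.
\item The $\infty$-category of $(n+1)$-categories is cartesian closed. Colimits of functors $V\colon\cX\to\nCat$ are computed pointwise. Writing $\Nat$ for the space of natural transformations, the Yoneda lemma gives $\Nat(\cX(X,-),V)\simeq V(X)_0$.
\end{itemize}

\begin{definition}
An $n$-type is \textbf{finite} if it has finitely many components and finite homotopy groups. An $n$-category $C$ is \textbf{finite} if each $C_j$ is finite.
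\end{definition}

Thus a category is finite if it is equivalent to one with finitely many morphisms. Finite $n$-types are closed under finite limits.

\begin{definition}
Let $n\ge0$ and $k\ge1$.
\begin{itemize}
\item $\cM_{n,k}$ is the $(n+1)$-category of those functors $(\Delta^{\op})^k\to\nCat$ that are monoids in each variable, meaning that the Segal maps $X([m])\to X([1])^m$ are equivalences for $m\ge0$. Its objects are the \textbf{$k$-tuply monoidal $n$-categories}.
\item The \textbf{forgetful functor} $U\colon\cM_{n,k}\to\nCat$ is evaluation at $([1],\dots,[1])$.
\item $\cF_{n,k}$ is the full sub-$(n+1)$-category on the objects $C$ with $UC$ finite.
\end{itemize}
We call $C$ \textbf{groupoidal} if $UC$ is an $n$-groupoid, and \textbf{discrete} if $UC$ is a set.
\end{definition}

For $n=1$ and $k=1,2,3$ we get the usual 2-categories of monoidal, braided and symmetric monoidal categories, with strong functors and all monoidal transformations \cite{js}, \cite[\S5.1.2]{ha}. For the column $n=2$, see \cite{stenzel}.

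An object $V$ of an $\infty$-category with finite products has an operad $\End(V)$, with $\End(V)(r)=\Map(V^r,V)$. By the additivity theorem \cite[Theorem 5.1.2.2]{ha}, the space of $k$-fold monoid structures on $V$ is the space of operad maps $E_k\to\End(V)$. In particular the groupoidal objects are the $E_k$-algebras in $n$-types. If $G$ is groupoidal, then cotensoring $C$ with the $j$-cell gives
\begin{equation}\label{cells}
\cM_{n,k}(G,C)_j\simeq\Map_{E_k}(G,C_j).
\end{equation}

\begin{lemma}\label{lifts}
The space of lifts of a functor $V\colon\cX\to\nCat$ to $\cM_{n,k}$ is naturally equivalent to $\Map(E_k,\End(V))$.
\end{lemma}

\begin{proof}
By the exponential law, a lift is a $k$-fold monoid structure on $V$ in the $\infty$-category of functors $\cX\to\nCat$.
\end{proof}

\section{Background on operads and completions}\label{background}

In this section we gather the known results that we will use. We fix $n$ and $k$, and write $E=E_k$. The space $E(r)$ is equivalent to the space of configurations of $r$ points in $\mathbb R^k$, so it is a $(k-2)$-connected finite complex up to homotopy. Also $E(0)$ is a point and $E(1)$ is contractible. For $k\ge2$ the cohomology of $E(r)$ is torsion-free and generated in degree $k-1$, where it has a basis pulled back along the $\binom r2$ projections to $E(2)\simeq S^{k-1}$ \cite{cohen}.

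\begin{definition}
The \textbf{completion} $\widehat X$ of a space $X$ is the limit of all the finite $n$-types under $X$. A cone $X\to(X_i)_{i\in I}$, with $I$ cofiltered, is an \textbf{approximation} if
\[
\colim_i\Map(X_i,Z)\longrightarrow\Map(X,Z)
\]
is an equivalence for every finite $n$-type $Z$.
\end{definition}

Any two approximations of $X$ by finite $n$-types define the same pro-object, so their limit is $\widehat X$. We need two facts about such limits; see \cite{am,sul} and \cite[Appendix E]{sag}.
\begin{itemize}
\item A cofiltered limit of non-empty finite $n$-types is non-empty.
\item Let $X$ be a finite product of spaces $E(r)$. If $k=1$ or $n=0$, then $\widehat X=\pi_0X$. If $k=2$ and $n\ge1$, then $\widehat X=K(\widehat{\pi_1X},1)$, since products of pure braid groups are good in the sense of Serre. If $k\ge3$, then $\pi_j\widehat X=\pi_jX\otimes\hZ$ for $j\le n$, and $\tau_{\le n}X\to\widehat X$ is an isomorphism on cohomology with finite coefficients.
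\end{itemize}
In particular, completion preserves products and components of these spaces. For any two of them we also have
\begin{equation}\label{idem}
\Map(\widehat X,\widehat Y)\simeq\Map(X,\widehat Y).
\end{equation}
For $k\ge3$ this follows from the statement about cohomology by obstruction theory. For $k=2$ it holds because homomorphisms between finitely generated profinite groups are continuous \cite{ns}.

A \textbf{completion of $E$} is a map of operads $E\to Q$ that is a completion in each arity.

\begin{lemma}\label{unique}
If $Q$ and $Q'$ are completions of $E$, then $\Map(Q,Q')\to\Map(E,Q')$ is an equivalence. In particular a completion is unique up to equivalence.
\end{lemma}

\begin{proof}
The dendroidal nerve embeds one-coloured operads fully faithfully in presheaves of spaces on the category of trees \cite{cm}. Its value on a tree is a finite product of spaces of operations. Write both mapping spaces as ends and apply (\ref{idem}).
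\end{proof}

We write $\hE=\hE_{n,k}$ for the completion; a construction of it is contained in Theorem~\ref{natural}. The lemma also holds for $\tau_{\le n}E$, by the universal property of truncation.

Finally we recall Drinfeld's group \cite{dr}. Let $P_r$ be the pure braid group, so that $\hP_3=\widehat F_2\times\hZ$, where $\widehat F_2$ is the free profinite group on the full twists $x_{12}$ and $x_{23}$. Given $\lambda=2m+1$ with $m\in\hZ$, and $f$ in the closed commutator subgroup of $\widehat F_2$, consider the new braiding and associator
\begin{equation}\label{twist}
c'_{u,v}=c_{u,v}\circ(c_{v,u}c_{u,v})^m,\qquad a'=a\circ f(x_{12},x_{23}).
\end{equation}
The pairs $(\lambda,f)$ for which these satisfy the pentagon and hexagon axioms, as equations between profinite braids, form a monoid under substitution. Its group of units is $\GT$. It contains $\Gal$ as a closed subgroup \cite{dr,ihara}.

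Profinite pure braids can be evaluated in a finite braided monoidal category $C$. So each $\sigma\in\GT$ gives a new one, $\sigma C$, with the same underlying category and tensor product.

\begin{theorem}[Horel \cite{horel}]\label{horel}
For $n\ge1$, the formulae (\ref{twist}) identify $\GT$ with $\pi_0\Aut(\hE_{n,2})$. Moreover $\Aut(E_2)\simeq O(2)$.
\end{theorem}

Horel proves this both for the operad in profinite spaces and for its limit in ordinary spaces. We use the latter version.

\section{Natural operations}\label{operations}

In this section we study the operad $\End(U)$ of the forgetful functor on $\cF=\cF_{n,k}$. Lemma~\ref{lifts} gives a tautological map $\iota\colon E\to\End(U)$. The operad $\End(U)$ also contains operations such as $x\mapsto x\otimes x$, so we first single out those that use each variable once.

\begin{definition}
Let $D=\{1,x,\infty\}$ be the commutative monoid in which $x^2=\infty$ is absorbing, regarded as a discrete object. An operation $w\in\Nat(U^r,U)$ is \textbf{multilinear} if
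\[
w_D(1,\dots,1,x,1,\dots,1)=x
\]
for each of the $r$ positions of $x$.
\end{definition}

\begin{lemma}\label{lands}
Every operad map $E\to\End(U)$ takes multilinear values.
\end{lemma}

\begin{proof}
By naturality along $\{1\}\to D$, every nullary operation takes the value $1$ on $D$. Substituting the nullary operation of $E$ into all but one input of a point of $E(r)$ gives a point of $E(1)$, which is connected to the identity.
\end{proof}

Our aim is to show that the multilinear operations are exactly $\hE$. The idea is to retain only the monomials without repeated variables, which form a structure with finitely many sorts.

\begin{definition}
Let $\cD$ be a family of non-empty subsets of $\underline r=\{1,\dots,r\}$, closed under taking non-empty subsets. A \textbf{$\cD$-algebra} $X$ is given by
\begin{itemize}
\item a space $X(S)$ for each $S\in\cD$, and
\item for each decomposition $S=S_1\sqcup\dots\sqcup S_m$ in $\cD$, a map
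\[E(m)\times X(S_1)\times\dots\times X(S_m)\longrightarrow X(S),\]
\end{itemize}
compatible with the composition, identity and symmetric group actions of $E$. It is \textbf{finite} if each $X(S)$ is a finite $n$-type.
\end{definition}

These are the algebras for a coloured operad with free symmetric group actions. So inverting weak equivalences gives the usual $\infty$-category of algebras \cite{ps}, which we call $\Alg_\cD$. It is monadic over $\cD$-indexed families of spaces, and geometric realisations are computed in each colour. The monad is
\[
(TY)(S)=\coprod_{\pi}E(|\pi|)\times\prod_{B\in\pi}Y(B),
\]
where $\pi$ runs over the partitions of $S$.

Now let $S$ be maximal in $\cD$, and put $\cD'=\cD\smallsetminus\{S\}$, with monad $T'$. For a $\cD'$-indexed family $Y$, let $\partial Y$ be the part of the coproduct above in which $|\pi|\ge2$.

\begin{lemma}\label{latching}
There is a functor $L$ from $\Alg_{\cD'}$ to spaces that preserves geometric realisations and satisfies $LT'Y\simeq\partial Y$ naturally. The $\infty$-category $\Alg_\cD$ is equivalent to that of triples
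\[
\big(H\in\Alg_{\cD'},\ K\text{ a space},\ LH\to K\big),
\]
with $H$ the restriction to $\cD'$ and $K$ the value at $S$.
\end{lemma}

\begin{proof}
Let $L$ be the left adjoint of restriction, followed by evaluation at $S$. Both of these preserve realisations. The left adjoint sends $T'Y$ to the free algebra on $Y$ extended by the empty space, whose value at $S$ is $\partial Y$.

The counit now gives a functor from $\Alg_\cD$ to triples. The forgetful functor from triples to families of spaces is conservative and preserves realisations, and it has the left adjoint
\[(Y,K)\mapsto(T'Y,\ \partial Y\sqcup K,\ \text{inclusion}).\]
So it is monadic. Our functor commutes with the forgetful functors, and it preserves free objects because $E(1)$ is contractible. It is therefore an equivalence \cite[Corollary 4.7.3.16]{ha}.
\end{proof}

Call a space $X$ \textbf{tame} if $Z^X=\Map(X,Z)$ is a finite $n$-type whenever $Z$ is. Complexes with finite skeleta are tame, so this includes the $E(m)$ and all finite $n$-types. Tame spaces are closed under finite products and coproducts.

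\begin{lemma}\label{products}
If $X\to(X_i)_{i\in I}$ and $Y\to(Y_i)_{i\in I}$ are approximations and all the spaces are tame, then $X\times Y\to(X_i\times Y_i)_{i\in I}$ is an approximation.
\end{lemma}

\begin{proof}
As $I$ is cofiltered we may take the colimit over pairs of indices. Then
\[
\colim_{i,j}\Map(X_i\times Y_j,Z)\simeq\colim_i\Map(Y,Z^{X_i})
\simeq\colim_i\Map(X_i,Z^Y)\simeq\Map(X\times Y,Z).\qedhere
\]
\end{proof}

\begin{proposition}\label{approx}
Let $X$ be a $\cD$-algebra with tame values, and let $I_X$ be the $\infty$-category of maps $X\to G$ with $G$ finite. Then $X(B)\to(G(B))_{G\in I_X}$ is an approximation for every $B\in\cD$.
\end{proposition}

\begin{proof}
Note that $I_X$ has finite limits, so is cofiltered. We use induction on the size of $\cD$, the empty case being trivial. Take $S$ and $\cD'$ as above, and let $X'$ be the restriction of $X$.

By Lemma~\ref{latching}, an object of $I_X$ is an object $H$ of $I_{X'}$ together with a map to a finite $n$-type $K$ from the pushout
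\[
P_H=X(S)\sqcup_{LX'}LH .
\]
So $I_X\to I_{X'}$ is a cartesian fibration, and a colimit over $I_X^{\op}$ can be computed first over the fibres and then over $I_{X'}^{\op}$.

If $B\ne S$, then $G(B)=H(B)$ is constant on each fibre, and each fibre has a terminal object. So the claim for $B$ is the induction hypothesis.

For $B=S$, the colimit of $\Map(K,Z)$ over the fibre at $H$ is $\Map(P_H,Z)$. Filtered colimits commute with pullbacks, so
\[
\colim_G\Map(G(S),Z)\simeq\Map(X(S),Z)\times_{\Map(LX',Z)}\colim_H\Map(LH,Z).
\]
It remains to show that $LX'\to(LH)_H$ is an approximation.

The bar resolution of $H$ expresses $\Map(LH,Z)$ as the totalisation of the spaces $\Map(\partial T'^{\,q}H,Z)$ for $q\ge0$, and likewise for $X'$. These spaces are $n$-types, so the totalisation is a finite limit and commutes with the colimit over $H$. Each $\partial T'^{\,q}H$ is a finite coproduct of finite products of spaces $E(m)$ and $H(B)$ with $B\in\cD'$. So $\partial T'^{\,q}X'\to(\partial T'^{\,q}H)_H$ is an approximation, by the induction hypothesis and Lemma~\ref{products}. This completes the induction.
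\end{proof}

We now return to ordinary algebras. A \textbf{non-unital algebra} is an algebra for the part of $E$ in positive arities. Forgetting the unit has a left adjoint $G\mapsto G_+=G\sqcup\{1\}$. This holds strictly, because $E(0)$ is a point, and hence also for $\infty$-categories, because both functors preserve weak equivalences.

Let $W_r$ be the free non-unital algebra on $r$ points. Let $I_r$ be the cofiltered $\infty$-category of maps $W_r\to G$ to non-unital algebras in finite $n$-types.

\begin{lemma}\label{prorep}
Evaluation at the $r$ marked points gives $\colim_{G\in I_r^{\op}}\cF(G_+,-)\simeq U^r$. Hence for any $V\colon\cF\to\nCat$ we have
\[
\Nat(U^r,V)\simeq\lim_{G\in I_r}V(G_+)_0 .
\]
\end{lemma}

\begin{proof}
We check the first statement on the $j$-cells of $C\in\cF$. By (\ref{cells}) we must compute $\colim_G\Map(G,C_j)$, taking maps of non-unital algebras. As $C_j$ is finite, this is $\Map(W_r,C_j)\simeq C_j^{\,r}$. The second statement follows by the Yoneda lemma.
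\end{proof}

\begin{theorem}\label{natural}
The multilinear operations on finite $k$-tuply monoidal $n$-categories form a suboperad of $\End(U)$, and $\iota$ exhibits it as the completion $\hE$.
\end{theorem}

\begin{proof}
For $r=0$ the empty algebra is initial in $I_0$, so $\Nat(U^0,U)$ is contractible. Let $r\ge1$.

Let $N$ be the commutative semigroup consisting of the non-empty subsets of $\underline r$ and an absorbing element $\infty$. The product of two subsets is their union if they are disjoint, and $\infty$ otherwise. Marking the singletons makes $N$ an object of $I_r$.

There is a homomorphism $D^r\to N_+$ sending the $i$th copy of $x$ to $\{i\}$, and the only element it sends to $\underline r$ is $(x,\dots,x)$. By naturality along this map and the projections $D^r\to D$, an operation is multilinear exactly when it sends $(\{1\},\dots,\{r\})$ to $\underline r$.

As $I_r$ is cofiltered, we may compute the limit in Lemma~\ref{prorep} over the slice $(I_r)_{/N}$. So the space of multilinear operations is
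\begin{equation}\label{fibres}
\lim_{W_r\to G\to N}G_{\underline r},
\end{equation}
where $G_S$ denotes the fibre of $G$ over $S\in N$.

Let $\cD$ consist of all non-empty subsets of $\underline r$. Taking the fibres over $\cD$ gives a functor $\rho$ from non-unital algebras over $N$ to $\cD$-algebras. It has a right adjoint, which adjoins a single absorbing point over $\infty$. Again this is a strict adjunction between functors that preserve weak equivalences. Both functors also preserve finiteness. So $\rho\colon(I_r)_{/N}\to I_{\rho W_r}$ is a left adjoint, and restricting along it does not change limits.

Thus (\ref{fibres}) is the limit of $H(\underline r)$ over $H\in I_{\rho W_r}$. Now $(\rho W_r)(S)\simeq E(|S|)$ is tame. By Proposition~\ref{approx} this limit is the completion of $E(r)$, and by construction the map to it from $E(r)$ is $\iota$.

Completion does not change the components of $E(r)$. So the multilinear operations are the components of $\End(U)$ that meet the image of $\iota$, and these form a suboperad.
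\end{proof}

\begin{remark}\label{large}
For $\cM_{n,k}$ the argument is much shorter. The functor $U^r$ is represented by $(\tau_{\le n}W_r)_+$, so Lemma~\ref{prorep} holds with $I_r$ replaced by the single object $\tau_{\le n}W_r$. The multilinear operations are its fibre over $\underline r$, which is $\tau_{\le n}E(r)$.
\end{remark}

\section{Unicity}\label{symmetries}

In this section $\cA$ is either $\cF_{n,k}$ or $\cM_{n,k}$. We show that the forgetful functor is determined by $\cA$ alone, and deduce the main theorem. We begin with the discrete objects, which are monoids if $k=1$ and commutative monoids otherwise.

\begin{lemma}\label{monoids}
Let $\Phi$ be a self-equivalence of the category of monoids, of commutative monoids, or of the finite objects in either. Then $U\cong U\Phi$.
\end{lemma}

\begin{proof}
In each case the monomorphisms are the injections, and the surjections are the maps that factor through no proper subobject. So $\Phi$ preserves both. Call a monoid \emph{basic} if it has a largest proper submonoid and no non-trivial automorphism. This property is preserved and reflected by $\Phi$.

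Let $Y$ be basic. Any $y$ outside its largest proper submonoid generates it. If $y^j$ is another generator, then $z\mapsto z^j$ is a surjective endomorphism. This is an automorphism, since $Y$ is finite or is $\mathbb N$, and so $y^j=y$. Thus $Y$ has a unique generator, and surjections between basic monoids preserve generators.

The monoids $\langle y\mid y^a=y^{a+b}\rangle$ with $a\ge2$ and $b\ge1$ are basic, and so is $\mathbb N$. It follows that the basic monoids in our category, with their surjections, form a cofiltered preorder, and that evaluation at the generator is a natural bijection
\[
\colim_Y\mathrm{Hom}(Y,X)\cong UX.
\]
The left-hand side is invariant under $\Phi$.
\end{proof}

\begin{proposition}\label{rigid}
For every self-equivalence $\Phi$ of $\cA$, the space of natural equivalences $U\simeq U\Phi$ is contractible.
\end{proposition}

\begin{proof}
An object $C$ is groupoidal if and only if every $\cA(X,C)$ is an $n$-groupoid. One direction is clear, and the other follows from Lemma~\ref{prorep} with $r=1$. In the same way, $C$ is discrete if and only if every $\cA(X,C)$ is a set. So $\Phi$ restricts to equivalences on both classes of objects. It therefore commutes with the reflection $\pi_0$ from groupoidal to discrete objects.

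Lemma~\ref{monoids} gives a natural bijection $\beta\colon U\cong U\Phi$ on discrete objects, and hence a natural bijection
\[
\beta\colon\pi_0UG\cong\pi_0U\Phi G
\]
for groupoidal $G$. We now extend $\beta$ to a natural transformation.

For $G\in I_1$, with marked point $x_G$, consider the component of $U\Phi(G_+)$ given by $\beta[x_G]$. These components form a diagram indexed by $I_1$. Its limit is non-empty: for $\cF_{n,k}$ it is a cofiltered limit of non-empty finite $n$-types, and for $\cM_{n,k}$ there is only one term. By Lemma~\ref{prorep}, a point of the limit gives $\alpha\colon U\to U\Phi$. Every element of a discrete object is the image of some $x_G$, so $\alpha$ agrees with $\beta$ on discrete objects.

Applying the same construction to $\Phi^{-1}$ and whiskering by $\Phi$, we get $\alpha'\colon U\Phi\to U$ extending $\beta^{-1}$. The composite $\alpha'\alpha$ is the identity on $D$, so it is a multilinear unary operation. By Theorem~\ref{natural} and Remark~\ref{large} the space of these is contractible, so $\alpha'\alpha\simeq1$. The same applies to $\alpha\alpha'$ after whiskering by $\Phi^{-1}$. So $\alpha$ is an equivalence.

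Finally, any automorphism of $U$ permutes $D$ and preserves the submonoid $\{1,\infty\}$, so it fixes $x$ and is multilinear. Hence $\Aut(U)$ is contractible.
\end{proof}

\begin{theorem}\label{unicity}
For all $n\ge0$ and $k\ge1$ there are equivalences of $\infty$-groups
\[
\Aut(\cF_{n,k})\simeq\Aut(\hE_{n,k})^{\op},\qquad
\Aut(\cM_{n,k})\simeq\Aut(\tau_{\le n}E_k)^{\op}.
\]
An automorphism of the operad corresponds to the functor that keeps each underlying $n$-category and precomposes the action of the operad with that automorphism.
\end{theorem}

\begin{proof}
Write $Q\subseteq\End(U)$ for the operad of multilinear operations, so that $Q$ is $\hE$ or $\tau_{\le n}E$. An endofunctor $\Phi$ of $\cA$ over $\nCat$ acts on $\End(U)$ by whiskering; call this action $\Phi^*$. The map $\Phi^*\iota$ lands in $Q$ by Lemma~\ref{lands}, and $\iota$ meets every component of $Q$, so $\Phi^*$ preserves $Q$. We obtain
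\[
\Map_{/\nCat}(\cA,\cA)\xrightarrow{\ \Phi\mapsto\Phi^*\ }\Map(Q,Q)\xrightarrow{\ \iota^*\ }\Map(E,Q),
\]
where the first map reverses composition.

The composite is an equivalence by Lemmas~\ref{lifts} and \ref{lands}; note that a lift of $U$ automatically takes values in $\cA$. The second map is an equivalence by Lemma~\ref{unique}. Hence so is the first, and it restricts to an equivalence on invertible components.

It remains to compare automorphisms over $\nCat$ with arbitrary ones. The fibres of $\Aut_{/\nCat}(\cA)\to\Aut(\cA)$ are contractible by Proposition~\ref{rigid}.
\end{proof}

From now on we identify a group with its opposite by inversion.

\section{The rows of the table}\label{rows}

Two parts of the table are now immediate. If $k=1$, then $\hE$ is the operad for monoids, whose only non-trivial automorphism reverses the product. So $\Aut(\cF_{n,1})\simeq\Z/2$. If $k\ge n+2$, then $\hE$ is terminal and $\Aut(\cF_{n,k})$ is contractible. The same statements hold for $\cM_{n,k}$.

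\subsection{The braided row}

Combining Theorems~\ref{unicity} and \ref{horel} gives the following.

\begin{theorem}\label{rowtwo}
For every $n\ge1$ we have $\pi_0\Aut(\cF_{n,2})\cong\GT$ and $\Aut(\cM_{n,2})\simeq O(2)$. In particular, every self-biequivalence of the 2-category of finite braided monoidal categories is equivalent to $C\mapsto\sigma C$ for exactly one $\sigma\in\GT$.
\end{theorem}

The two components of $O(2)$ give the identity and the mirror symmetry $(\lambda,f)=(-1,1)$. So no other symmetry of the finite totality extends to all braided monoidal categories.

We can now count the comparisons with degenerate structures. By \cite[\S4.2]{cg}, the doubly degenerate objects of $\mathbf{Icon\text{-}Icon}$ form a 2-category equivalent to $\cM_{1,2}$. The triply degenerate objects of the next iterate form one equivalent to $\cM_{1,3}$. Both equivalences just forget the degenerate cells, so they respect finiteness.

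\begin{corollary}
Up to equivalence,
\begin{itemize}
\item there are exactly two biequivalences from doubly degenerate weak $\mathbf{Icon}$-categories to braided monoidal categories;
\item the biequivalences between their finite parts form a $\GT$-torsor;
\item there is exactly one biequivalence from the triply degenerate structures to symmetric monoidal categories, with or without finiteness.
\end{itemize}
\end{corollary}

\subsection{Higher rows}

Suppose now that $3\le k\le n+1$. An endomorphism of $\hE$ acts on $\pi_{k-1}\hE(2)=\hZ$ by a scalar, which we call its \textbf{degree}. The next proof uses the operad of pairs from \cite{sinha}, and a description of equivariant self-maps of spheres in the manner of Becker and Schultz \cite{bs}.

\begin{theorem}\label{metastable}
Let $k\ge3$ and $k-1\le n\le2k-4$. Then the degree is an isomorphism $\Gamma_{n,k}\cong\hZ^\times$. For $j\ge1$ we have
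\[
\pi_j\Aut(\cF_{n,k})\cong\pi_j(\RP^{k-1}_+\wedge R),
\]
where $R$ is the $(n-k+1)$-truncation of the profinitely completed sphere spectrum.
\end{theorem}

\begin{proof}
For a $\Sigma_2$-space $Y$, let $C_Y(r)$ be the space of $\Sigma_2$-equivariant maps from the set of ordered pairs of distinct elements of $\underline r$ to $Y$. These spaces form an operad: in a composite, a pair within one block takes its label from the inner operation, and any other pair takes it from the outer one. If $P(0)=P(1)=*$, then operad maps $P\to C_Y$ are the same as $\Sigma_2$-maps $P(2)\to Y$.

Model $E$ by the Fulton--MacPherson operad, which is a point in arities $0$ and $1$ and is $S^{k-1}$ in arity 2. Take $Y$ to be the completion of $S^{k-1}$. The map $E(r)\to(S^{k-1})^{\binom r2}$ is a homology isomorphism in degrees at most $2k-3$, between simply connected spaces. So it is an isomorphism on $\pi_j$ for $j\le2k-4$. Hence $E\to C_Y$ is a completion, and $\hE\simeq C_Y$.

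In Fresse's Reedy model structure on operads with $P(0)=*$, the Fulton--MacPherson operad is cofibrant, and mapping spaces agree with those among all operads \cite{fresse,ftw}. The operad $C_Y$ is fibrant there, as its matching maps are isomorphisms in arities above 2. Using Lemma~\ref{unique} we get
\[
\Map(\hE,\hE)\simeq\Map(E,C_Y)\simeq\Map_{\Sigma_2}(S^{k-1},Y).
\]

This is the space of sections of the fibrewise completion of $S^{k-1}\times_{\Sigma_2}S^{k-1}\to\RP^{k-1}$. Base this sphere bundle at the diagonal. Stereographic projection then identifies it with $S^\tau$, the fibrewise one-point compactification of the tangent bundle. As $n\le2k-4$, the Freudenthal theorem identifies its fibrewise completion with $\Omega^\infty(S^\tau\wedge R)$. By Poincar\'e duality the space of sections is $\Omega^\infty(\RP^{k-1}_+\wedge R)$, which gives the higher homotopy groups.

The set of components is $\pi_0R=\hZ$. The element $a$ is obtained by modifying the diagonal section by $a$ in a small disc. This disc has two preimages in $S^{k-1}$, and each contributes $a$ to the degree, since conjugating by the antipodal map preserves degree. So the degree is $1+2a$, and it identifies $\pi_0\Map(\hE,\hE)$ with $1+2\hZ$, which contains $\hZ^\times$.

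An endomorphism has unit degree exactly when it is an equivalence on $Y$. It is then an equivalence in every arity, because it commutes with the projections to arity 2.
\end{proof}

The same proof without completion gives $\pi_0\Aut(\cM_{n,k})\cong\{\pm1\}$ in this range.

\begin{theorem}
For all $3\le k\le n+1$, the group $\Gamma_{n,k}$ is solvable and the degree $\Gamma_{n,k}\to\hZ^\times$ is surjective.
\end{theorem}

\begin{proof}
Boavida de Brito and Horel \cite[Theorem E]{bh} show that every $p$-adic unit is the degree of an automorphism of the $p$-completion of $E$. Since $\hE$ is the product of the $n$-truncated $p$-completions, the degree is surjective.

For solvability, the case $n=k-1$ is covered by Theorem~\ref{metastable}. So it suffices to show that truncation $\Gamma_{n,k}\to\Gamma_{n-1,k}$ has abelian kernel when $n\ge k$. An element of the kernel is represented by an automorphism $g$ of $\hE_{n,k}$ over $\hE_{n-1,k}$.

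Put $X=\hE_{n,k}(r)$ and $X'=\tau_{\le n-1}X$. For each $m\ge1$ there is an exact sequence
\[
H^n(X';\Z/m)\to H^n(X;\Z/m)\to\mathrm{Hom}(\pi_nX,\Z/m)\to H^{n+1}(X';\Z/m).
\]
The group $H^n(X;\Z/m)=H^n(E(r);\Z/m)$ is spanned by products of classes of degree $k-1<n$, so the first map is onto. Hence the last map is injective, and $g$ acts trivially on $\mathrm{Hom}(\pi_nX,\Z/m)$. As $\pi_nX$ is residually finite, $g$ acts trivially on $\pi_nX$.

On dendroidal nerves, $\hE_{n,k}\to\hE_{n-1,k}$ is an $n$-gerbe, and we have shown that $g$ preserves its band. The homotopy classes of automorphisms of a banded $n$-gerbe form the $n$th cohomology group of the base with coefficients in the band \cite[\S7.2.2]{htt}. So the kernel is a quotient of an abelian group.
\end{proof}

\section{Galois conjugates}\label{galois}

A non-trivial symmetry might still send every object to an equivalent one. In this section we show that this does not happen in the braided row. It is enough to work with groupoids, which belong to $\cF_{n,2}$ for all $n\ge1$.

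The group $\GT$ acts continuously on each $\hP_r$, in such a way that a pure braid $b$ acts on a left-bracketed product in $\sigma C$ as $\sigma(b)$ does in $C$. By (\ref{twist}), the action on $\hP_2=\hZ$ is multiplication by $\lambda$, and on $\hP_3$ it satisfies
\[
x_{12}\mapsto x_{12}^\lambda,\qquad x_{23}\mapsto f^{-1}x_{23}^\lambda f.
\]
The following argument is known from the study of regular dessins d'enfants; see \cite{guillot}.

\begin{lemma}\label{moves}
Every $\sigma\ne1$ in $\GT$ moves some open normal subgroup of $\hP_3$.
\end{lemma}

\begin{proof}
Suppose that $\sigma$ fixes them all. Then it fixes all the open normal subgroups of $\widehat F_2$, the quotient of $\hP_3$ by its centre. By a theorem of Jarden \cite{jarden}, an automorphism of $\widehat F_2$ with this property is inner, say $z\mapsto g^{-1}zg$. Abelianising gives $\lambda=1$.

The centraliser of a free generator is the closed subgroup that it generates \cite{hr}. So $g=x_{12}^a$ and $f=x_{23}^bx_{12}^a$ for some $a,b\in\hZ$. As $f$ lies in the closed commutator subgroup, $f=1$.
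\end{proof}

We now encode subgroups of $\hP_3$ in braided monoidal groupoids. The construction is modelled on the finite quotients of the truncated braid operad used for GT-shadows \cite{dll}. We use the two-strand braids as labels, to prevent an equivalence from permuting the generators.

Fix $t\ge1$ and $e\ge2$, and choose distinct positive multiples $m_{ij}$ of $e$ for $1\le i<j\le3t$.

\begin{definition}
Let $\Omega$ be a finite set of $t$-tuples $\omega=(\omega_1,\dots,\omega_t)$ of open normal subgroups of $\hP_3$, each containing all $e$th powers. Take the free strict braided monoidal category on the letters $(\omega,i)$, with $\omega\in\Omega$ and $1\le i\le3t$. Its objects are words and its morphisms are coloured braids. We define $B(\Omega)$ to be the following quotient.
\begin{itemize}
\item All words with a repeated letter, or of length at least 4, become a single object with only an identity morphism.
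\item On the two letters $(\omega,i),(\omega,j)$, we kill the $m_{ij}$th power of the full twist.
\item On the three letters $(\omega,3s-2),(\omega,3s-1),(\omega,3s)$ in this order, we kill the pure braids lying in $\omega_s$. We transport this relation to the other orderings by conjugation.
\item On any other two or three distinct letters, we identify all parallel morphisms.
\end{itemize}
\end{definition}

These relations respect composition because the subgroups are normal. For tensor products, the only case to check is a relation on two letters tensored with a third letter, forming one of the special triples. The result is then an $e$th power, so it lies in $\omega_s$. Thus $B(\Omega)$ is a finite strict braided monoidal groupoid.

\begin{proposition}\label{encode}
We have $B(\Omega)\simeq B(\Omega')$ only if $\Omega=\Omega'$. For $\sigma\in\GT$ we have $\sigma B(\Omega)\simeq B(\sigma^{-1}\Omega)$.
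\end{proposition}

\begin{proof}
The letters are the indecomposable elements of the monoid of isomorphism classes, so an equivalence induces a bijection of letters. For distinct letters $u$ and $v$, the order of $\Aut(u\otimes v)$ is $m_{ij}>1$ if they are $(\omega,i)$ and $(\omega,j)$, and is $1$ otherwise.

So the bijection preserves the partition of the letters into blocks indexed by tuples. On each block it induces a permutation of $\{1,\dots,3t\}$ fixing every two-element subset, and this must be the identity. Finally, $\omega_s$ is the kernel of the action of $\hP_3$ on the product of the $s$th special triple in the block $\omega$, and a braided equivalence preserves this kernel. Hence $\Omega=\Omega'$.

For the second statement, the coherence theorem \cite{js} gives a strong braided functor to $\sigma B(\Omega)$ from the free category on the letters, sending each word to its left-bracketed product. On a word with $r\le3$ distinct letters, it acts on automorphisms by
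\[
P_r\longrightarrow\hP_r\xrightarrow{\ \sigma\ }\hP_r\longrightarrow\Aut_{B(\Omega)}(\text{word}).
\]
This map is onto, because $P_r$ is dense and the target is finite. For $r=2$ its kernel is the same as for $B(\Omega)$, since $\lambda$ is a unit. On a special triple its kernel is $P_3\cap\sigma^{-1}(\omega_s)$.

So after renaming $(\omega,i)$ as $(\sigma^{-1}\omega,i)$, the functor descends to an equivalence of groupoids $B(\sigma^{-1}\Omega)\to\sigma B(\Omega)$. Its monoidal constraints descend too, as they are identities whenever the product is the collapsed object.
\end{proof}

\begin{theorem}\label{belyi}
A subgroup of $\GT$ is the stabiliser of the equivalence class of a finite braided monoidal category if and only if it is open. In particular, for every $n\ge1$ the group $\GT$ acts faithfully on the equivalence classes of objects of $\cF_{n,2}$.
\end{theorem}

\begin{proof}
On a finite category $C$, the formulae (\ref{twist}) depend only on the images of $m$ and $f$ in finite quotients. So $\sigma C=C$ for $\sigma$ near $1$, and the stabiliser is open.

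Conversely, let $H$ be an open subgroup. By Lemma~\ref{moves}, each element outside $H$ moves some open normal subgroup of $\hP_3$. The set of elements moving a given subgroup is open, and the complement of $H$ is compact. So there is a non-empty tuple $\omega=(\omega_1,\dots,\omega_t)$ whose stabiliser lies in $H$.

The orbit $\Omega=H\omega$ is finite. If $\sigma\Omega=\Omega$, then $\sigma\omega=h\omega$ for some $h\in H$, so $\sigma\in H$. Thus the stabiliser of $\Omega$ is $H$. Take $e$ to be a common exponent of the groups $\hP_3/\omega_s$. By Proposition~\ref{encode}, the stabiliser of the class of $B(\Omega)$ is $H$.

Faithfulness follows because the open subgroups have trivial intersection.
\end{proof}

So the 2-category of finite braided monoidal categories determines $\GT$ together with its topology. We define the \textbf{field of moduli} of such a category to be the fixed field of the stabiliser of its class in $\Gal$.

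\begin{corollary}
The fields of moduli of finite braided monoidal categories are exactly the number fields.
\end{corollary}

\begin{proof}
Stabilisers are open, so fields of moduli are number fields. Conversely, let $G\le\Gal$ be open. Choose an open normal subgroup $N$ of $\GT$ with $N\cap\Gal\le G$. Then $GN$ is open in $\GT$ and meets $\Gal$ in $G$, so we can apply Theorem~\ref{belyi} to it.
\end{proof}

\end{document}
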